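\documentclass[12pt]{amsart}
\usepackage{amssymb,geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{dfn}[equation]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
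\newcommand{\eps}{\varepsilon}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Spec}{\operatorname{Spec}}
\renewcommand{\Im}{\operatorname{Im}}

\title[$K$-cohomology of infinite rank]
{$K$-cohomology of infinite rank and the Brown--Gersten--Quillen spectral sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Brown--Gersten--Quillen spectral sequence of a smooth projective variety need not degenerate modulo torsion, and that the $K$-cohomology of a regular scheme of finite type over $\Z$ need not be finitely generated. For an explicit threefold, smooth and projective over $\Z[1/5]$, the differential $H^0(\cK_4)\to H^2(\cK_5)$ has image of infinite rank. This is the first differential that the Adams operations do not force to be torsion. We also obtain: (1) a finitely generated field whose unramified Milnor $K_4$ has infinite rank; (2) smooth varieties with differentials of infinite order on any prescribed page.
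\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that the $K$-cohomology of a smooth variety can differ from its $K$-theory by much more than torsion, already for a projective threefold over $\Q$.

Let $X$ be a regular scheme, and let $\cM^p(X)$ be the category of coherent modules supported in codimension at least $p$. These categories give rise to the Brown--Gersten--Quillen (BGQ) spectral sequence \cite[\S7]{Quillen73}
\[
E_1^{p,q}=\coprod_{x\in X^{(p)}}K_{-p-q}(\kappa(x))\Rightarrow K_{-p-q}(X).
\]
Its second page consists of the \emph{$K$-cohomology groups} $H^p(X,\cK_{-q})$, by which we mean the cohomology of the Gersten complexes. Over a field they are the Zariski cohomology groups of the sheaves $\cK_{-q}$. The Chow groups lie on the diagonal $p+q=0$.

Near this diagonal the differentials are torsion. The argument with Adams operations, due to Soul\'e \cite{Soule85}, covers every differential leaving a term with $-p-q\leq3$ (see Remark \ref{rem:sharp}). The orders of differentials were studied by Merkurjev \cite{Merkurjev10} and by Haution and Merkurjev \cite{HM}, whose paper is our starting point. These results leave two basic questions. Does the BGQ spectral sequence always degenerate at $E_2$ modulo torsion, as the motivic spectral sequence does? If $X$ is of finite type over $\Z$, is its second page finitely generated, as Bass's conjecture \cite{Bass73} predicts for the abutment?

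We answer both questions in the negative. Let $\cX$ be the desingularized fibre square of the universal elliptic curve with a point of order $5$. It is smooth and projective over $\Z[1/5]$, and its generic fibre is birational to a rigid Calabi--Yau threefold. We prove the following.
\begin{enumerate}
\item The differential
\[
d_2\colon H^0(X,\cK_4)\to H^2(X,\cK_5)
\]
has image of infinite rank for $X=\cX$, and for $X=\cX_k$ where $k$ is any field of characteristic zero (Theorem \ref{th:main}).
\item The group of elements of $K_4^M(\Q(\cX))$ that are unramified on $\cX$ has infinite rank (Theorem \ref{th:milnor}). Thus the finite generation of $S$-units and of tame kernels of number fields does not extend to Milnor $K$-groups of function fields.
\item For every $r\geq2$ there is a smooth variety whose differential $d_r$ is not torsion (Theorem \ref{th:pages}).
\end{enumerate}
These statements are unconditional. They do not contradict Bass's conjecture for $K$-groups or motivic cohomology, since the two groups of infinite rank that we construct cancel in the spectral sequence. The varieties in (3) are not projective, and we prove nothing in positive characteristic.

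The differential in (1) is an obstruction, with values in $K_3$ of residue fields, to extending an unramified class across codimension two. The possibility of such an obstruction is familiar. For instance, Doran and Kerr \cite[Theorem 0.1]{DK} complete toric symbols of length four under the assumption that the base field is totally real, and such a field has finite $K_3$. We know of no earlier example in which the obstruction was shown to have infinite order. Unramified Milnor $K$-groups over separably closed fields have recently been studied in \cite{CTS}.

The examples come from the Griffiths group, which accounts for the analogous differential in the Bloch--Ogus spectral sequence \cite{BO}. Its infinite rank was used by Ayoub \cite{Ayoub} to disprove a different finiteness property of motives. Given a curve on our threefold defined over a number field $M$ and an element of $K_3(M)$, the trace of their product is a class in $H^2(\cK_5)$ over $\Q$. As $M$ grows, we obtain infinitely many independent classes over a fixed base. The difficulty is to make them vanish in $K$-theory, where no finite generation theorem is available.

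In Section \ref{sec:reg} we use Beilinson's regulator to detect classes in the spectral sequence. In Section \ref{sec:eis} we recall the Eisenstein symbol. In Section \ref{sec:cm} we restrict it to graphs of complex multiplications, and show that the resulting classes span a finite dimensional subspace of $K_3(\cX)_\Q$. Section \ref{sec:indep} proves that their span in $K$-cohomology is infinite dimensional, by a variant of Schoen's method \cite{Schoen86}. Statements (1) and (2) are deduced in Section \ref{sec:appl}. Statement (3) is proved in Section \ref{sec:pages}, which depends only on Section \ref{sec:reg}.

We use the following notation. For an abelian group $A$ we write $A_\Q=A\otimes\Q$. If $Z$ is closed in a regular scheme $X$, then $K_n^Z(X)=K'_n(Z)$ is $K$-theory with supports. An element of $K_n(X)_\Q$ has \emph{weight} $j$ if each Adams operation $\psi^k$ multiplies it by $k^j$. The cohomology of a complex variety is singular cohomology unless otherwise specified, and $H_\cD$ is Deligne--Beilinson cohomology.

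\section{A regulator on the spectral sequence}\label{sec:reg}

Fix $r\geq2$. For a regular integral scheme $X$ set
\[
T_r(X)=(E_r^{r,1-3r})_\Q.
\]
This is the target of the differential $d_r$ on $(E_r^{0,-2r})_\Q$. In particular $T_2(X)=H^2(X,\cK_5)_\Q$. Every element $\xi\in K_{2r-1}(\cM^r(X))_\Q$ has a class $[\xi]\in T_r(X)$. If $Z\subset X$ is closed of codimension at least $r$ and $y\in K_{2r}(X-Z)_\Q$, then the generic value of $y$ survives to the $r$th page, and $d_r(y)=[\partial y]$ by the definition of $d_r$. The localization sequence therefore gives:

\begin{lemma}\label{lem:hit}
If $\xi\in K_{2r-1}(\cM^r(X))_\Q$ has trivial image in $K_{2r-1}(X)_\Q$, then $[\xi]=d_r(y)$ for some $y\in K_{2r}(X-Z)_\Q$, with $Z$ closed of codimension at least $r$.\qed
\end{lemma}

\begin{dfn}
Let $X$ be a smooth connected complex variety. A cycle of codimension $r$ with rational coefficients is \emph{negligible} if its class in $H^{2r}_D(X,\Q)$ vanishes for some closed subset $D\neq X$ containing its support. We denote by $\cG^r(X)$ the $\Q$-vector space of cycles of codimension $r$ modulo negligible ones.
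\end{dfn}

Negligible cycles are homologous to zero. If $X$ is defined over $\Q$, then $\Aut(\CC)$ acts on $\cG^r(X)$, by comparison with $\ell$-adic cohomology.

We will use the Chern character with supports
\[
\ch_j\colon K_n^Z(X)\to H^{2j-n}_{\cD,Z}(X,\R(j)).
\]
It is multiplicative, commutes with pull-backs and boundary maps, vanishes in weights other than $j$, and satisfies the Riemann--Roch theorem (see \cite{Beilinson85,Gillet81,Jannsen88}). On $K_{2r-1}(\CC)$ its only nonzero component is $\ch_r$, with values in $\CC/\R(r)\simeq\R$. We denote this homomorphism by $\reg$.

\begin{proposition}\label{prop:rho}
Let $X$ be a smooth connected complex variety. There is a homomorphism $\rho\colon T_r(X)\to\cG^r(X)\otimes\R$ with the following properties.
\begin{enumerate}
\item If $Z\subset X$ is integral of codimension $r$ and $x\in K_{2r-1}(\CC)$, then $\rho$ takes the class of $x\cdot[\cO_Z]$ to $\reg(x)Z$.
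\item If $Z$ has codimension at least $r$ and $y\in K_{2r}(X-Z)_\Q$ has weight $j\neq2r$, then $\rho(d_r(y))=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $D\subset X$ closed there is an exact sequence
\[
0\to\frac{H^{2r}_D(X,\CC)}{H^{2r}_D(X,\R(2r))+F^{2r}}\to H^{2r+1}_{\cD,D}(X,\R(2r))\to F^{2r}H^{2r+1}_D(X,\CC).
\]
If $D$ has codimension $c$, then $F^jH^n_D(X,\CC)=0$ for $j>n-c$. Indeed, this group is built from the groups $H^{n-2c'}(S,\CC)(-c')$, where the $S$ are smooth strata of $D$, of codimensions $c'\geq c$. Since $\CC=\R(2r)\oplus\R(2r-1)$, we obtain for $c\geq1$ an injection
\begin{equation}\label{eq:inj}
H^{2r}_D(X,\R(2r-1))\hookrightarrow H^{2r+1}_{\cD,D}(X,\R(2r)),
\end{equation}
which is bijective for $c\geq2$.

An element of $E_1^{r,1-3r}$ is represented by some $\xi\in K_{2r-1}^{Z-Z'}(X-Z')$, where $Z$ and $Z'$ have codimensions at least $r$ and $r+1$. By \eqref{eq:inj}, the class $\ch_{2r}(\xi)$ is a real cycle of codimension $r$ supported on $Z$. This cycle does not change when $Z$ or $Z'$ is enlarged.

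Suppose that $\xi$ vanishes on the $r$th page. Then it vanishes in $K_{2r-1}(\cM^1/\cM^{r+1})$. After enlarging $Z'$, it therefore vanishes in $K_{2r-1}^{D-Z'}(X-Z')$ for some closed $D\neq X$ containing $Z$. By \eqref{eq:inj} the class of the cycle $\ch_{2r}(\xi)$ is zero in
\[
H^{2r}_{D-Z'}(X-Z',\R)=H^{2r}_D(X,\Q)\otimes\R .
\]
So this cycle is a real combination of negligible cycles, and $\ch_{2r}$ induces a homomorphism $\rho$.

Property (1) follows from $\ch_{2r}(x\cdot[\cO_Z])=\ch_r(x)\ch_r[\cO_Z]$, because $\ch_r[\cO_Z]$ is the cycle class of $Z$. Property (2) follows from $\ch_{2r}(\partial y)=\partial\ch_{2r}(y)$.
\end{proof}

Flat pull-backs induce morphisms of BGQ spectral sequences. So if $X$ is smooth over a subring of $\CC$, with $X_\CC$ connected, we also write $\rho$ for the composite $T_r(X)\to T_r(X_\CC)\to\cG^r(X_\CC)\otimes\R$.

\section{The Eisenstein class}\label{sec:eis}

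\subsection{The threefold}
Set $R=\Z[1/5]$. Let $Y$ be the moduli scheme over $R$ of elliptic curves with a point of exact order $5$, and let $(\cE,P)$ be the universal pair. Explicitly, $Y$ is the open subscheme $t(t^2-11t-1)\neq0$ of $\A^1_R$, and
\begin{equation}\label{eq:tate}
\cE\colon\ y^2+(1-t)xy-ty=x^3-tx^2,\qquad P=(0,0).
\end{equation}
The curve $\cE$ extends to a family $\overline\cE\to\Pp^1_R$ whose total space is smooth and projective over $R$, and whose singular fibres are N\'eron polygons with $5,5,1,1$ sides \cite{DR}. The fibre square of $\overline\cE$ has ordinary double points, with local equation $xy=x'y'$, at the pairs of nodes.

\begin{dfn}
We denote by $\cX$ the blow-up of $\overline\cE\times_{\Pp^1}\overline\cE$ along the locus of pairs of nodes. It is smooth and projective over $R$, and contains $\cA=\cE\times_Y\cE$ as an open subscheme.
\end{dfn}

The complex points of $Y$ are the pairs $(\CC/(\Z+\Z w),1/5)$, with $w$ in the upper half-plane modulo $\Gamma_1(5)$. Let $u_1,u_2$ be the coordinates on the two factors of $\cA$. We need the following standard facts (see \cite{Schoen88,Scholl90}). The space $H^3(\cX_\CC,\Q)$ has dimension $2$, and $H^{3,0}$ is spanned by
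\[
\omega=f(w)\,dw\wedge du_1\wedge du_2,\qquad f(w)=\eta(w)^4\eta(5w)^4=\sum_{n\geq1}f_ne^{2\pi inw}.
\]
Here $f$ is the cusp form of weight $4$ for $\Gamma_0(5)$ with $f_1=1$. In particular:
\begin{itemize}
\item The periods of $\omega$ form a lattice $\Pi\subset\CC$.
\item The automorphism $\langle2\rangle$ of $\cA$ that replaces $P$ by $2P$ preserves $\omega$.
\item The Hodge structure $H^3(\cX_\CC,\Q)$ is irreducible. It injects into the cohomology of every dense open subset, because $H^{3,0}$ does.
\end{itemize}

\begin{lemma}\label{lem:boundary}
The kernel of $K_3(\cX)_\Q\to K_3(\cA)_\Q$ is finite dimensional.
\end{lemma}

\begin{proof}
Over a finite \'etale extension $R'$ of $R$, the N\'eron polygons become standard and $\cX-\cA$ is stratified by split tori. The $K'$-groups of these tori are finitely generated, since those of $R'$ are \cite{Quillen73b}. By localization and transfer, $K'_3(\cX-\cA)_\Q$ is finite dimensional.
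\end{proof}

\subsection{Construction of the class}
The class defined below is a case of Beilinson's Eisenstein symbol \cite{Beilinson86}, whose restrictions to curves with complex multiplication were studied by Deninger \cite{Deninger89}. We include the construction and the computation of the regulator in the form we need.

Let $C\subset\cE$ be the subgroup generated by $P$, and set $u_0=-u_1-u_2$. The group
\[
W=C^2\rtimes(S_3\times\{\pm1\})
\]
acts on $\cA$ by translations, permutations of $u_0,u_1,u_2$, and inversion. Let $\eps$ be the character of $W$ given by the sign of the permutation. A superscript $\eps$ will denote the $\eps$-isotypic component.

Let $\cA^\circ\subset\cA$ be the complement of the fifteen divisors $u_j=c$, where $c\in C$. The involution $(u_0,u_1,u_2)\mapsto(-u_0,-u_2,-u_1)$ fixes the divisor $u_0=0$ pointwise. By conjugation we see that
\begin{equation}\label{eq:fixed}
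\text{each of the divisors is fixed pointwise by some $g\in W$ with $\eps(g)=-1$.}
\end{equation}
The divisors are disjoint away from the $25$ sections $C^2$. Thus the $K'$-groups of both strata of $\cA-\cA^\circ$ have zero $\eps$-component, and $K_3(\cA)^\eps_\Q\simeq K_3(\cA^\circ)_\Q^\eps$. The same argument applies to the singular cohomology of a complex fibre.

The function $h=(x-x(P))(x-x(2P))$ on $\cE$ has divisor $C-5\cdot[0]$.

\begin{dfn}
We denote by $e\in K_3(\cA)^\eps_\Q$ the element whose restriction to $\cA^\circ$ is $\{h(u_0),h(u_1),h(u_2)\}^\eps$.
\end{dfn}

\subsection{The regulator}
Let $(E,P)$ be a complex point of $Y$. Write $E=\CC/\Lambda$, and let $v$ be the covolume of $\Lambda$. The characters of $E$ are the functions $\chi_\gamma(u)=\exp(\pi(u\bar\gamma-\bar u\gamma)/v)$, for $\gamma\in\Lambda$. Set
\[
\Phi(E,P)=\sum_{\gamma\in\Lambda,\ \chi_\gamma(P)\neq1}\frac{v^2}{|\gamma|^4}.
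\]
For an endomorphism $\alpha\in\CC$ of $E$, let $\Gamma_\alpha\subset E^2$ be its graph. Let $x_\alpha\in K_3(\CC)_\Q$ be the push-forward of $e|_{\Gamma_\alpha}$ to the point.

\begin{proposition}\label{prop:reg}
There is a real constant $c_0\neq0$, independent of $(E,P,\alpha)$, such that
\[
\reg(x_\alpha)=c_0\Im(\alpha)\,\Phi(E,P).
\]
\end{proposition}

\begin{proof}
We write $\doteq$ for equality up to a nonzero absolute constant. On a smooth surface we have $H^3_\cD(-,\R(3))=H^2(-,\R(2))$, so that $\ch_3(e|_{E^2})\in H^2(E^2,\R)^\eps$. As the tangent bundle of $\Gamma_\alpha$ is trivial, the Riemann--Roch theorem gives
\[
\reg(x_\alpha)\doteq\int_{\Gamma_\alpha}\ch_3(e).
\]
The space $H^2(E^2,\CC)^\eps$ is spanned by $du_1\wedge du_2$, its conjugate, and
\[
\mu=du_1\wedge d\bar u_2+d\bar u_1\wedge du_2 .
\]
We have $\int_{\Gamma_\alpha}\mu=-4v\Im(\alpha)$ and $\int_{E^2}\mu\wedge\mu=-8v^2$. It therefore suffices to prove that
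\begin{equation}\label{eq:pairing}
\int_{E^2}\ch_3(e)\wedge\mu\doteq v\,\Phi(E,P).
\end{equation}

Set $l=\log|h|$, $l_j=l(u_j)$ and $a_j=\arg h(u_j)$. Up to sign, the regulator of $\{h(u_0),h(u_1),h(u_2)\}$ is represented by the closed form
\[
\vartheta=\sum_{j\in\Z/3}l_j\Big(\frac13\,dl_{j+1}\wedge dl_{j+2}-da_{j+1}\wedge da_{j+2}\Big)
\]
(see \cite{Goncharov95}). This form is integrable on $E^2$. By Stokes' formula, its derivative as a current is a sum of integrable $1$-forms carried by the fifteen curves. (A sphere of radius $\delta$ around a point of $C^2$ contributes only $O(\delta\log\delta)$.) By \eqref{eq:fixed}, the current $\vartheta^\eps$ is closed. Its class agrees with $\pm\ch_3(e)$ on the complement of the curves, and hence on $E^2$, since restriction is injective on $\eps$-components.

Since $\mu=\mu^\eps$, the integral in \eqref{eq:pairing} is thus $\pm\int\vartheta\wedge\mu$. The three terms of $\vartheta$ contribute equally, and the $(1,1)$-part of the term $j=0$ is
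\[
-\tfrac23\,l_0(\partial l_1\wedge\bar\partial l_2+\bar\partial l_1\wedge\partial l_2).
\]
Write $l=\sum c_\gamma\chi_\gamma$. We obtain
\[
\int_{E^2}\vartheta\wedge\mu\doteq\int_{E^2}l(-u_1-u_2)\,\frac{\partial l}{\partial u}(u_1)\,\frac{\partial l}{\partial\bar u}(u_2)\,d\mathrm{vol}=-\pi^2\sum_{\gamma\neq0}|\gamma|^2c_\gamma^3 .
\]
The last equality is the value at $0$ of the Fourier series of a triple convolution. This convolution is continuous because $l\in L^3$ and the derivatives of $l$ are in $L^{3/2}$, and we are about to see that the series converges absolutely.

The equation $\Delta l=2\pi(\delta_C-5\delta_0)$ shows that, for $\gamma\neq0$, we have $c_\gamma=0$ if $\chi_\gamma(P)=1$, and $c_\gamma=5v/(2\pi|\gamma|^2)$ otherwise. This proves \eqref{eq:pairing}.
\end{proof}

\section{Classes on fibres with complex multiplication}\label{sec:cm}

Let $m$ be a prime number. For an elliptic curve $E$ over a scheme $B$, let $B_m$ be the scheme of endomorphisms $\alpha$ of $E$ such that $\alpha^2=-m$. It is finite and unramified over $B$, and its formation commutes with base change. Write $\pi\colon E_m\to B_m$ for the pull-back of $E$. Powers of $E$ will be fibre powers over $B$. We have finite morphisms
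\begin{align*}
g\colon&\ E_m\to E^2,&(\alpha,u)&\mapsto(u,\alpha u),\\
g^{(2)}\colon&\ E_m\times_{B_m}E_m\to E^4,&(\alpha,u,u')&\mapsto(u,\alpha u,u',\alpha u').
\end{align*}

Take first $B=Y$. The scheme $Y_m$ is finite over $R$. Indeed, it is finite over the $j$-line, and its image lies in the zero locus of the modular polynomial of level $m$ evaluated at $(j,j)$, whose leading coefficient is $-1$. The scheme $(Y_m)_\CC$ is reduced: the Hodge line is an eigenline of $\alpha$, which has distinct eigenvalues on $H^1$, so it cannot be deformed. The composite $g\colon\cE_m\to\cA\subset\cX$ is finite, and its image has codimension at least $2$.

\begin{dfn}
We set
\[
\xi_m=g_*\pi^*\pi_*(g^*e)\in K_3(\cM^2(\cX))_\Q ,
\]
where $g^*e$ is viewed in $K'_3(\cE_m)_\Q$.
\end{dfn}

The pull-back of $\xi_m$ to $\cX_\CC$ is
\begin{equation}\label{eq:xiC}
\sum_{(E,P,\alpha)\in Y_m(\CC)}x_\alpha\cdot[\cO_{\Gamma_\alpha}].
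\end{equation}

The class $\xi_m$ is obtained from $e$ by a correspondence which does not involve the point $P$, and we now show that there are few such correspondences. Let
\[
T=\Spec R[a_1,a_2,a_3,a_4,a_6,\Delta^{-1}]
\]
be the scheme of nonsingular Weierstrass equations, with its elliptic curve $E_T$. The next lemma is in the spirit of Belorousski's computation of the Chow rings of moduli spaces of pointed elliptic curves \cite{Belorousski}.

\begin{lemma}\label{lem:fg}
The group $K_0(E_T^4)$ is finitely generated.
\end{lemma}

\begin{proof}
Stratify $E_T^4$ according to the coincidences among the four points and the origin. Each stratum is isomorphic to the scheme $F_n$ of Weierstrass curves with $n\leq4$ distinct affine points $(x_j,y_j)$. The $n$ equations
\[
y_j^2+a_1x_jy_j+a_3y_j=x_j^3+a_2x_j^2+a_4x_j+a_6
\]
are linear in the coefficients $a_i$. Up to signs, their matrix consists of the values of $1,x,y,x^2,xy$ at the $n$ points. These functions form a basis of the sections of $\cO(5\cdot[0])$, and $n<5$. By Riemann--Roch, the matrix has rank $n$ at every point of $F_n$.

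Hence $F_n$ is open in an affine bundle over an open subscheme of $\A_R^{2n}$, and $K'_0(F_n)$ is a quotient of $K_0'(R)=\Z$. We conclude by localization.
\end{proof}

\begin{proposition}\label{prop:finite}
The images of the elements $\xi_m$ span a finite dimensional subspace of $K_3(\cX)_\Q$.
\end{proposition}

\begin{proof}
For an elliptic curve $E$ over a regular scheme $B$, set $\delta_m(B)=[g^{(2)}_*\cO]\in K_0(E^4)$. This class commutes with flat base change.

Let $\widetilde Y$ be the scheme of points of exact order $5$ on $E_T$. It is \'etale over $T$. It is also smooth over $Y$, being a torsor under the group of changes of Weierstrass coordinates. So $\delta_m(\widetilde Y)$ is the pull-back of both $\delta_m(T)$ and $\delta_m(Y)$. The equation \eqref{eq:tate} gives a section of $\widetilde Y\to Y$. Restricting along it, we find that $\delta_m(Y)$ lies in the image of $K_0(E_T^4)\to K_0(\cE^4)$. By Lemma \ref{lem:fg}, the classes $\delta_m(Y)$ belong to a finitely generated group.

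Let $p_1,p_2\colon\cE^4=\cA\times_Y\cA\to\cA$ and $q_1,q_2\colon\cE_m\times_{Y_m}\cE_m\to\cE_m$ be the projections. The projection formula and flat base change give
\[
p_{2*}\big(\delta_m(Y)\cdot p_1^*e\big)=g_*q_{2*}q_1^*(g^*e)=g_*\pi^*\pi_*(g^*e)\in K_3(\cA)_\Q .
\]
Thus the images of the $\xi_m$ in $K_3(\cA)_\Q$ span a finite dimensional space. The statement now follows from Lemma \ref{lem:boundary}.
\end{proof}

\section{Independence}\label{sec:indep}

Let $\cP$ be the set of primes $m$ such that $m\equiv1\pmod{84}$ and $m\equiv2\pmod5$. Write $\cG=\cG^2(\cX_\CC)$. We will show that the elements $\rho[\xi_m]\in\cG\otimes\R$, for $m\in\cP$, span an infinite dimensional space. The idea of playing small Abel--Jacobi invariants against a Galois-theoretic bound on torsion is taken from Schoen \cite{Schoen86} (see also \cite{Lilienfeldt}). We need in addition to control the real coefficients.

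\subsection{The Galois action}
Let $m\in\cP$ and $L=\Q(i\sqrt m)$. The ring of integers of $L$ is $O=\Z[i\sqrt m]$, its units are $\pm1$, and the primes $3,5,7$ are inert. Let $G$ be the ray class group of $L$ modulo $5$, and $M$ the ray class field. An element $t\in(O/5)^\times=\F_{25}^\times$ defines a class $[t]\in G$.

By the theory of complex multiplication \cite[Chapter 5]{Shimura}, the map
\[
\mathfrak b\mapsto(\CC/\mathfrak b^{-1},\,1/5,\,i\sqrt m),
\]
defined on integral ideals prime to $5$, identifies $G$ with the set of points of $Y_m(\CC)$ where $\alpha=i\sqrt m$. The group $\Aut(\CC/L)$ acts on this set by translations, through the Artin map. In particular the action is transitive, with stabilizers $\Aut(\CC/M)$. The automorphism $\langle2\rangle$ acts by multiplication by $[2]$.

For $s\in G$ we consider the following cycles on $\cX_\CC$, the first of which lies in the fibre corresponding to $s$:
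\[
z_s=\Gamma_{i\sqrt m}-\Gamma_{-i\sqrt m},\qquad z'_s=z_s+z_{[2]s}.
\]
By \eqref{eq:xiC} and Propositions \ref{prop:rho} and \ref{prop:reg},
\begin{equation}\label{eq:rhoxi}
\rho[\xi_m]=c_0\sqrt m\,\sum_{s\in G}\Phi(s)\,z_s .
\end{equation}

\begin{lemma}\label{lem:generate}
Let $V\subset\cG$ be a subspace stable under $\Aut(\CC)$. If $\rho[\xi_m]\in V\otimes\R$, then $z'_s\in V$ for all $s\in G$.
\end{lemma}

\begin{proof}
Let $s$ be the class of $\mathfrak b$. The lattice $\Lambda=\mathfrak b^{-1}$ has covolume $\sqrt m/N\mathfrak b$, and $\Lambda/5\Lambda=\F_{25}$. We have $\chi_\gamma(1/5)=1$ if and only if the residue of $\gamma$ lies in $\F_5$. As $\gamma$ runs over the elements with a given residue $t\neq0$, the ideal $\gamma\mathfrak b$ runs once over the integral ideals of the class $[t]s$. In terms of partial zeta functions, we therefore have
\[
\Phi(s)=m\sum_{t\in\F_{25}-\F_5}\zeta(2,[t]s).
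\]
For a character $\chi$ of $G$ this yields
\[
\sum_{s\in G}\chi(s)\Phi(s)=m\prod_{\mathfrak p\nmid5}\big(1-\chi(\mathfrak p)N\mathfrak p^{-2}\big)^{-1}\cdot\sum_{t\in\F_{25}-\F_5}\overline{\chi[t]} .
\]
The Euler product converges absolutely, so it is nonzero. If $\chi[2]=1$, then $\chi$ is trivial on $\F_5^\times$ and the last sum equals $20$ or $-4$. All other characters satisfy $\chi[2]=-1$, because $[2]^2=[-1]=1$. It follows that $1+[2]$ belongs to the ideal of $\R[G]$ generated by $\varphi=\sum\Phi(s)s$.

Consider the linear map $\R[G]\to(\cG/V)\otimes\R$ taking $s$ to $z_s$. It kills $\varphi$ by \eqref{eq:rhoxi}. It kills all translates of $\varphi$, since $V$ is stable under $\Aut(\CC/L)$. Hence it kills $(1+[2])s$ for every $s$.
\end{proof}

\subsection{Abel--Jacobi invariants of negligible cycles}

\begin{lemma}\label{lem:bound}
There is an integer $N>0$ with the following property. Let $m\in\cP$, and let $z$ be a negligible $1$-cycle on $\cX_\CC$ with integer coefficients, invariant under $\Aut(\CC/M)$. If $\beta$ is an integral $3$-chain with boundary $z$, then $N\int_\beta\omega\in\Pi$.
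\end{lemma}

\begin{proof}
Write $X=\cX_\CC$, and let $Z$ be the support of $z$. There is an exact sequence
\[
0\to H_3(X)\to H_3(X,Z)\to H_2(Z).
\]
Since $z$ is negligible, it is the boundary of a class $\beta'\in H_3(X,Z;\Q)$ carried by a divisor. The form $\omega$ vanishes on that divisor. So the class $\lambda=\beta-\beta'\in H_3(X,\Q)$ satisfies $\int_\lambda\omega=\int_\beta\omega$. We must bound the denominator of $\lambda$.

Identify $H_3(X,Z)\otimes\Z_\ell$ with $H^3(X-Z,\Z_\ell(2))$, on which $\Aut(\CC/M)$ acts. In $H^3(X-Z,\Q_\ell(2))$, the class $\beta'$ is the only one with boundary $z$ that vanishes on a dense open subset, because $H^3(X,\Q_\ell)$ injects into the cohomology of every such subset. Thus $\beta'$ is invariant. For $\sigma\in\Aut(\CC/M)$, the class $\sigma\lambda-\lambda=\sigma\beta-\beta$ then comes from $H^3(X,\Z_\ell(2))$. This means that the image $\lambda_\ell$ of $\lambda$ in $H^3(X,\Z_\ell(2))\otimes\Q_\ell/\Z_\ell$ is invariant.

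Let $q\in\{3,7\}$, with $q\neq\ell$. The prime $q$ is inert in $L$ and $q^2\equiv-1\pmod5$. So $q$ is unramified in $M$, with residue degree dividing $4$. As $\cX$ is smooth and projective at $q$, the element $\lambda_\ell$ is fixed by the fourth power of a Frobenius element $\mathrm{Fr}_q$. It is therefore killed by
\[
n_q=\det\big(1-\mathrm{Fr}_q^4\mid H^3(X,\Q_\ell(2))\big).
\]
By Deligne's theorem \cite{Deligne74}, $n_q$ is a rational number independent of $\ell$, and it is nonzero because $H^3(2)$ is pure of weight $-1$. We may take for $N$ the absolute value of the product of the numerators of $n_3$ and $n_7$.
\end{proof}

\subsection{Cycles near a cusp}
Fix an integer $a>1$ prime to $420$. By Dirichlet's theorem, there are infinitely many $m\in\cP$ with $m\equiv-1\pmod a$. For such an $m$, and for $0<b<a$ with $b^2\equiv1\pmod a$, set
\[
\tau_b=\frac{b+i\sqrt m}{a},\qquad Q_b(w)=a(w-\tau_b)(w-\bar\tau_b)=aw^2-2bw+c_b,
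\]
where $c_b=(b^2+m)/a\in\Z$. With $\alpha=i\sqrt m$ we have
\begin{equation}\label{eq:alpha}
\alpha\cdot1=a\tau_b-b,\qquad\alpha\cdot\tau_b=b\tau_b-c_b .
\end{equation}
So $(\CC/(\Z+\Z\tau_b),1/5,\alpha)$ corresponds to an element of $G$. We denote the associated cycles by $z_b$ and $z'_b$.

\begin{lemma}\label{lem:small}
Let $b\neq b'$ be as above and $\delta>0$. For all sufficiently large $m\in\cP$ with $m\equiv-1\pmod a$, the cycle $z'_b-z'_{b'}$ is the boundary of an integral chain $\beta$ such that $0<|\int_\beta\omega|<\delta$.
\end{lemma}

\begin{proof}
Since $\langle2\rangle$ preserves $\omega$, it suffices to find such a chain in $\cA(\CC)$ for $z_b-z_{b'}$, with $\delta/2$ in place of $\delta$.

Let $E_w=\CC/(\Z+\Z w)$, and let $e_1,e_2$ be the basis of $H_1(E_w,\Z)$ with periods $1,w$. Integration of $du_1\wedge du_2$ identifies the locally constant families of symmetric tensors in $H_1(E_w)^{\otimes2}\subset H_2(E_w^2,\Z)$ with the polynomials $Aw^2+2Bw+C$, where $A,B,C\in\Z$. In its fibre, $z_b$ has class $2(e_1\otimes\alpha e_2-e_2\otimes\alpha e_1)$. By \eqref{eq:alpha} this tensor is symmetric, with polynomial $-2Q_b$. The difference
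\[
-2(Q_b-Q_{b'})=4(b-b')w-2(c_b-c_{b'})
\]
equals $\nu(w+1)-\nu(w)$ for a polynomial $\nu$ of the same kind.

Let $H>0$ be large. Transport the class of $z_b$ vertically from $\tau_b$ to height $H$, and then horizontally to $iH$. Do the same with $z_{b'}$. The difference of the two resulting classes bounds the chain obtained by transporting $\nu$ along the loop $[iH,iH+1]$. Adding chains contained in fibres, on which $\omega$ vanishes, we obtain a chain $\beta_H$ with boundary $z_b-z_{b'}$. The horizontal paths contribute $O(H^2e^{-2\pi H})$ to the integral of $\omega$. Hence
\[
\lim_{H\to\infty}\int_{\beta_H}\omega=\pm2(I_b-I_{b'}),\qquad I_b=\int_{\tau_b}^{i\infty}f(w)Q_b(w)\,dw .
\]

Set $y=\sqrt m/a$. Since $Q_b(\tau_b+is)=-as(2y+s)$, we have
\[
I_b=-ia\sum_{n\geq1}f_ne^{2\pi in\tau_b}\Big(\frac{2y}{(2\pi n)^2}+\frac2{(2\pi n)^3}\Big)
=-\frac{iay}{2\pi^2}\,e^{-2\pi y}\big(e^{2\pi ib/a}+o(1)\big)
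\]
as $m\to\infty$. As $e^{2\pi ib/a}\neq e^{2\pi ib'/a}$, the difference $I_b-I_{b'}$ is nonzero for large $m$, and tends to zero. We take $\beta=\beta_H$ with $H$ large enough.
\end{proof}

\begin{proposition}\label{prop:infinite}
The elements $\rho[\xi_m]$, for $m\in\cP$, span an infinite dimensional real subspace of $\cG\otimes\R$.
\end{proposition}

\begin{proof}
Assume the contrary. Then all these elements lie in $V\otimes\R$, where $V\subset\cG$ is spanned by finitely many curves defined over $\overline\Q$. Adding their conjugates, we may assume that $V$ is stable under $\Aut(\CC)$. This group then acts on $V$ through a finite quotient, say of order $n$.

By Lemma \ref{lem:generate}, for each $m\in\cP$ the classes of the cycles $z'_s$ lie in $V$. They form one orbit under $\Aut(\CC/L)$, so at most $n$ of them are distinct.

Let $a$ be a product of $n$ distinct primes larger than $7$. There are $2^n>n$ square roots of $1$ modulo $a$. Hence, for every $m\in\cP$ with $m\equiv-1\pmod a$, one of the cycles $z'_b-z'_{b'}$ with $b\neq b'$ is negligible. It is also invariant under $\Aut(\CC/M)$. Let $\delta$ be the length of a shortest nonzero vector of $N^{-1}\Pi$. Since there are only finitely many pairs $(b,b')$, Lemmas \ref{lem:bound} and \ref{lem:small} contradict each other for large $m$.
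\end{proof}

\section{Applications to \texorpdfstring{$K$}{K}-cohomology}\label{sec:appl}

Let $\Xi\subset K_3(\cM^2(\cX))_\Q$ be the span of the elements $\xi_m$, and let $\Xi_0$ be the kernel of $\Xi\to K_3(\cX)_\Q$. By Proposition \ref{prop:finite}, the subspace $\Xi_0$ has finite codimension in $\Xi$. By Proposition \ref{prop:infinite}, its image under $\rho$ is infinite dimensional. Applying Lemma \ref{lem:hit}, we obtain:

\begin{proposition}\label{prop:y}
There are closed subsets $Z_n\subset\cX$ of codimension at least $2$ and elements $y_n\in K_4(\cX-Z_n)_\Q$, for $n\geq1$, such that the elements $\rho(d_2(y_n))$ are linearly independent.\qed
\end{proposition}

\begin{theorem}\label{th:main}
Let $X=\cX$, or $X=\cX_k$ where $k$ is a field of characteristic zero. Then the image of the BGQ differential
\[
d_2\colon H^0(X,\cK_4)\to H^2(X,\cK_5)
\]
has infinite rank.
\end{theorem}

\begin{proof}
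The homomorphism $\rho$ factors through $T_2(\cX_k)$ whenever $k$ embeds in $\CC$. So the elements $d_2(y_n)$ are linearly independent on $\cX$ and over such fields. For general $k$, a linear relation would already hold over a finitely generated subfield, and this subfield embeds in $\CC$.
\end{proof}

Since $d_2$ vanishes on the image of $K_4(X)$, we deduce:

\begin{corollary}
For the regular scheme $X=\cX$ of finite type over $\Z$, and for the smooth projective threefold $X=\cX_\Q$, the groups $H^0(X,\cK_4)$ and $H^2(X,\cK_5)$ have infinite rank. So does the cokernel of $K_4(X)\to H^0(X,\cK_4)$.\qed
\end{corollary}

The Adams operations allow us to pass to Milnor $K$-theory.

\begin{theorem}\label{th:milnor}
Let $F$ be the function field of $\cX$. The kernel of the tame symbols
\[
K_4^M(F)\to\coprod_{x\in\cX^{(1)}}K_3^M(\kappa(x))
\]
has infinite rank.
\end{theorem}

\begin{proof}
The space $K_4(\cX-Z_n)_\Q$ is the direct sum of its weight spaces \cite{Soule85}. By Proposition \ref{prop:rho}(2), replacing $y_n$ by its component of weight $4$ does not change $\rho(d_2(y_n))$. After this replacement, the restrictions of the $y_n$ to $F$ are linearly independent, have weight $4$, and have zero boundary at each point of $\cX^{(1)}$.

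For a field $\kappa$, the weight $j$ subspace of $K_j(\kappa)_\Q$ is $K_j^M(\kappa)_\Q$ \cite[Th\'eor\`eme 2]{Soule85}. Under this identification, boundary maps agree with tame symbols up to sign. Thus the kernel in the statement becomes infinite dimensional after tensoring with $\Q$.
\end{proof}

\section{Higher pages}\label{sec:pages}

Fix $r\geq2$ and $k=\Q(i)\subset\CC$. In this section $H_M$ denotes motivic cohomology \cite{MVW}, extended to pairs as in \cite{CD}. By Borel's theorem there is an element
\[
x\in K_{2r-1}(k)_\Q=H^1_M(k,\Q(r))
\]
with $\reg(x)\neq0$ (see \cite{Burgos}). We construct a cycle which is not homologous to zero, but whose product with $x$ vanishes.

For an open subset $B\subset\A^r_k$, let $\partial B$ be the union of the faces $t_j=0$ and $t_j=1$ of $B$. Let $\theta\in H^r_M(\A^r,\partial\A^r;\Q(0))$ be the canonical generator. The next lemma uses Suslin's rational contraction \cite{Suslin03}.

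\begin{lemma}\label{lem:B}
There is an open subset $B\subset\A^r$ such that $\theta\cdot x$ vanishes in the group $H_M^{r+1}(B,\partial B;\Q(r))$, while $\theta$ is nonzero in $H^r(B(\CC),\partial B(\CC);\Q)$.
\end{lemma}

\begin{proof}
Let $\cF$ be the presheaf of finite correspondences to $\Gm^r$ with rational coefficients, modulo those supported on the subtori $g_j=1$. Then $\Q(r)[r]$ is the Suslin complex of $\cF$. Using the cubical form of this complex, we represent $x$ by a section of $\cF$ on $\A^{r-1}$ which vanishes on all faces. Lift it to a finite correspondence $S\subset\A^{r-1}\times\Gm^r$.

The formula $\phi(t,g)=(1+t(g_j-1))_j$ defines a morphism $\phi\colon\Omega\to\Gm^r$, where $\Omega\subset\A^1\times\Gm^r$ is open and contains the fibres $t=0,1$. Since the support of $S$ is finite over $\A^{r-1}$, there is an open subset $B\subset\A^r$, containing the hyperplanes $t_r=0,1$, over which $S\times\A^1$ is a finite correspondence to $\Omega$. Composing with $\phi$ gives a section of $\cF$ on $B$.

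This section vanishes on the face $t_r=0$. It vanishes on the faces $t_j=0,1$ for $j<r$, because $\phi$ preserves the subtori. On the face $t_r=1$ it represents $x$. Now $\theta\cdot x$ is, up to sign, the coboundary of the relative class defined by $x$ on this last face. We have extended that class to $B$, relative to all the other faces. Hence its coboundary is zero.

The set $B$ contains all vertices of the cube, so it meets each face, of any dimension, in a dense open subset. In singular cohomology, the kernel of the restriction from $(\A^r,\partial\A^r)$ to $(B,\partial B)$ therefore comes from cohomology groups of faces with supports in proper closed subsets. These mixed Hodge structures have positive weights, whereas $\theta$ has weight zero.
\end{proof}

\begin{theorem}\label{th:pages}
For every $r\geq2$ there is a smooth variety $U$ of dimension $2r$ over $\Q(i)$ such that the image of $d_r\colon E_r^{0,-2r}\to E_r^{r,1-3r}$ contains an element of infinite order.
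\end{theorem}

\begin{proof}
With $B$ as in Lemma \ref{lem:B}, let $U\subset B\times\A^{2r}$ be given by the equations
\[
a_jb_j=t_j(1-t_j),\qquad j=1,\dots,r.
\]
It is open in a product of smooth affine quadric surfaces. Let $\partial U$ be the preimage of $\partial B$. The functions $a_j$ are invertible on $U-\partial U$. Since the cohomology of $(U,\partial U)$ is a module over that of $U-\partial U$, we may form
\[
\theta\cdot\{a_1,\dots,a_r\}\in H^{2r}_M(U,\partial U;\Q(r)).
\]
Let $c\in\CH^r(U)_\Q$ be its image. Then $c\cdot x=0$ by Lemma \ref{lem:B}.

We claim that $c$ is not homologous to zero. Choose a semialgebraic relative $r$-cycle $\beta$ on $(B(\CC),\partial B(\CC))$ with $\theta(\beta)\neq0$. The formulas $a_j=s_j|t_j(1-t_j)|^{1/2}$ and $|b_j|=|a_j|$ determine a continuous map
\[
B(\CC)\times(S^1)^r\to U(\CC).
\]
It pulls $\theta\cdot\{a_1,\dots,a_r\}$ back to the product of $\theta$ with a generator of $H^r((S^1)^r)$. So this class is nonzero on the image of $\beta\times(S^1)^r$. Over each face one of the circles is collapsed, so the boundary of this image is carried by a set of dimension at most $2r-2$. The image therefore comes from $H_{2r}(U(\CC))$, which proves the claim.

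Let $\tilde c\in K_0(U)_\Q$ be the element of weight $r$ corresponding to $c$. It lifts to $K_0(\cM^r(U))_\Q$, and we let $\xi$ be the product of $x$ with such a lift. The image of $\xi$ in $K_{2r-1}(U)_\Q$ corresponds to $c\cdot x=0$. By Lemma \ref{lem:hit}, the class $[\xi]$ lies in the image of $d_r$. By Proposition \ref{prop:rho}(1), the cohomology class of $\rho[\xi]$ is $\reg(x)\,c\neq0$.
\end{proof}

Up to a shift, the spectral sequence of a smooth variety $X$ is a direct summand of that of $X\times\Pp^1$, by push-forward along a section and along the projection. The same holds for $X\times\Gm$, by multiplication by the coordinate and the boundary map at the origin. The first operation raises $p$ by one and preserves $-p-q$. The second preserves $p$ and raises $-p-q$ by one. Hence:

\begin{corollary}\label{cor:range}
Let $r\geq2$, $p\geq0$ and $n\geq2r$. There is a smooth variety over $\Q(i)$ for which the differential $d_r$ on $E_r^{p,-p-n}$ is not torsion.\qed
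\end{corollary}

\begin{remark}\label{rem:sharp}
The Adams operations act on the spectral sequence \cite{Soule85}. Modulo torsion, $d_r$ takes classes of weight $j$ in $K_n$ of residue fields to classes of weight $j-r$ in $K_{n-1}$. The weights occurring in $K_n$ of a field lie between $\min(n,2)$ and $n$. So $d_r$ is torsion for $n\leq3$ and $r\geq2$, and Corollary \ref{cor:range} gives exactly the places where $d_2$ can fail to be torsion.

The Beilinson--Soul\'e conjecture says that the weights in $K_n$ exceed $n/2$ when $n>0$. It implies that $d_r$ is torsion for $n<2r$. If it holds, the range in Corollary \ref{cor:range} is thus optimal on every page.
\end{remark}

\end{document}
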